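\documentclass{amsart}

\usepackage{amsfonts,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}

\begin{document}
\title{Sum-product estimates in finite fields below the two-thirds threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The optimal estimate $\max\{|A+A|,|A\cdot A|\}\ge c\sqrt{q|A|}$ for $A\subset\F_q$ was known for $|A|\ge q^{2/3}$. We prove it for $|A|\ge q^{39/59+\epsilon}$ in every finite field and for $|A|\ge q^{7/11+\epsilon}$ in prime fields, and we show that it can fail below $q^{5/9}$. We also obtain the sum-product exponent $6/5$, uniformly in the characteristic, for sets which are not concentrated on a dilate of a subfield of nearly their own size.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

An arithmetic progression has a small sumset
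$$A+A=\{a+a':a,a'\in A\},$$
and a geometric progression has a small product set
$$A\cdot A=\{aa':a,a'\in A\}.$$
Erd\H os and Szemer\'edi \cite{ES} showed that for a set of integers one of the two has at least $c|A|^{1+\delta}$ elements, for some $\delta>0$. Over the reals, Elekes \cite{El} derived the exponent $5/4$ from the Szemer\'edi--Trotter theorem and Solymosi \cite{So} reached $4/3-\epsilon$. The conjectured exponent $2-\epsilon$ is now known to be false for real numbers \cite{BSSZ}.

The study of the finite field problem began with Bourgain, Katz and Tao \cite{BKT}. Hart, Iosevich and Solymosi \cite{HIS} proved that if $A\subset\F_q$, $|A+A|=m_1$ and $|A\cdot A|=m_2$, then
$$|A|^3\le C\big(q^{-1}m_1^2m_2|A|+q^{1/2}m_1m_2\big).$$
This gives growth for sets larger than $q^{1/2}$, with no assumption about subfields. Garaev \cite{Ga}, by an argument valid in every finite field, strengthened it to
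\begin{equation}\label{garaev}
m_1m_2\ge c\min\{q|A|,\ |A|^4/q\}.
\end{equation}
Consequently
\begin{equation}\label{optimal}
\max\{|A+A|,|A\cdot A|\}\ge c\sqrt{q|A|}
\end{equation}
whenever $|A|\ge q^{2/3}$. The right side of (\ref{optimal}) cannot be increased for any size $N$ of $A$. Indeed, as in \cite{Ga}, take a geometric progression of length about $\sqrt{qN}$, and intersect it with a suitable translate of a set of that size with small sumset (a subspace over the prime field plus an arithmetic progression).

For $q=p$ prime, the second term in (\ref{garaev}) has been superseded. The exponent $6/5$ was obtained in \cite{RRS} for $|A|<p^{5/8}$, and $5/4-\epsilon$ in \cite{MS} for $|A|<p^{1/2}$. Recently Lewko \cite{Le} and Miao and Xie \cite{MX} proved the Szemer\'edi--Trotter theorem in characteristic $p$. It gives the bound $c|A|^{5/4}$ for $|A|\le p^{2/3}$ \cite{MX}, and the exponents $52/41-\epsilon$ for $|A|\le p^{41/71}$ and $49/38-\epsilon$ for $|A|\le p^{1/3}$ \cite{Le}. None of these results gives (\ref{optimal}) below $p^{2/3}$. In an extension field they apply only to sets smaller than the characteristic. For sets that avoid subfields in a general $\F_q$, the exponent $12/11-\epsilon$ is due to Li and Roche-Newton \cite{LR1}.

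We prove the following results. The first lowers the threshold $2/3$ in all finite fields.

\begin{theorem}\label{main}
Let $\epsilon>0$ and let $A\subset\F_q$ with $|A|\ge2q^{1/2}$. Then
$$\max\{|A+A|,|A\cdot A|\}\ge c_\epsilon\min\left\{\sqrt{q|A|},\ |A|^{\frac65}+\frac{|A|^{\frac{41}{23}}}{q^{\frac8{23}+\epsilon}}\right\}.$$
In particular, the optimal bound (\ref{optimal}) holds, with a constant depending on $\epsilon$, whenever $|A|\ge q^{\frac{39}{59}+\epsilon}$.
\end{theorem}

This gains a power of $q$ over the bound for the maximum given by (\ref{garaev}) throughout the range $2q^{1/2}\le|A|\le q^{2/3-\epsilon}$. In prime fields we can go further.

\begin{theorem}\label{prime}
Let $\epsilon>0$, let $p$ be prime and let $A\subset\F_p$. Then
$$\max\{|A+A|,|A\cdot A|\}\ge c_\epsilon\min\left\{\sqrt{p|A|},\ \frac{|A|^{\frac85}}{p^{\frac15+\epsilon}}\right\}.$$
In particular, (\ref{optimal}) holds, with a constant depending on $\epsilon$, whenever $|A|\ge p^{\frac7{11}+\epsilon}$.
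\end{theorem}

This exceeds all the prime field bounds quoted above when $p^{7/12}\le|A|\le p^{2/3-\epsilon}$. At $|A|=p^{7/11}$ the exponent is $9/7-\epsilon$.

The term $|A|^{6/5}$ in Theorem \ref{main} comes from a statement about sets of every size.

\begin{theorem}\label{structure}
Let $A\subset\F_q$, $|A+A|=m_1$ and $|A\cdot A|=m_2$. Then either
$$m_1^2m_2^2\max\{m_1,m_2\}\ge c|A|^6,$$
or more than half of $A$ lies in a dilate $\lambda F$ of a subfield $F\subseteq\F_q$ with
$$|F|\le Cm_1m_2/|A|.$$
\end{theorem}

If $|A|\ge2q^{1/2}$, then $F$ can only be $\F_q$, so
\begin{equation}\label{sixfifths}
\max\{m_1,m_2\}\ge c\min\big\{\sqrt{q|A|},\ |A|^{6/5}\big\}.
\end{equation}
Under the hypothesis of \cite{LR1}, that $|A\cap\lambda F|\le|F|^{1/2}$ for all $\lambda$ and all subfields $F$, Theorem \ref{structure} replaces the exponent $12/11-\epsilon$ by $6/5$.

One might hope that (\ref{optimal}) holds as soon as $|A|\ge Cq^{1/2}$. This is false.

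\begin{theorem}\label{example}
Let $q$ be a cube and let $N$ be an integer with $q^{1/2}\le N\le\frac12q^{2/3}$. Then there is a set $A\subset\F_q$ with $|A|=N$ and
$$|A+A|\le q^{2/3},\qquad|A\cdot A|\le8N^2q^{-1/3}.$$
\end{theorem}

For these sets (\ref{optimal}) fails when $N=o(q^{5/9})$. The inequality $m_1m_2\ge cq|A|$ fails as soon as $N=o(q^{2/3})$, so Theorem \ref{main} has no analogue for the product $m_1m_2$. When $N\approx q^{1/2}$, both sets have size $O(N^{4/3})$; an example with exponent $5/3$ was given in \cite{CCS}. Thus the true threshold exponent for (\ref{optimal}) over all finite fields lies between $5/9$ and $39/59$, and the true sum-product exponent at $|A|=2q^{1/2}$ lies between $6/5$ and $4/3$. We have not determined either number.

Theorems \ref{main} and \ref{prime} start from Garaev's exponential sum. If (\ref{optimal}) fails, this sum must be large on a large set of frequencies, and we show that multiplication by their reciprocals hardly expands $A$. We use these reciprocals as the slopes in Elekes's configuration. In prime fields the argument is then finished by the theorem of Lewko and Miao--Xie, which we quote in the form given in \cite[Theorem 1]{Le}.

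\begin{theorem}\label{st}
There are at most $3(mn)^{2/3}+m+n+mn/p$ incidences between $m$ points and $n$ lines in $\F_p^2$.
\end{theorem}

In $\F_q$ this bound is false with $q$ in place of $p$. Our substitute says that a configuration violating the Szemer\'edi--Trotter bound satisfies a Frobenius relation of low degree. The degree of a rational function is the larger of the degrees of its numerator and denominator in lowest terms.

\begin{theorem}\label{frobenius}
Let $\F_q$ have characteristic $p$. Let $P\subset\F_q^2$ have $m$ points, and let $k$ be an integer with $2\le k\le\sqrt m$. Let $L$ be a set of $n\ge250m^2/k^3$ non-vertical lines, on each of which $k$ points of $P$ are marked. Then there are a line $\ell\in L$, a power $h\ge p$ of $p$, and a non-constant $\Phi\in\F_q(U)$ with
$$\deg\Phi\le\frac{20m^2}{nk^2},\qquad h\deg\Phi\le\frac{5m}k,$$
such that $\Phi(x^h)=x$ for at least $3k/4$ of the points $(x,y)$ marked on $\ell$.
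\end{theorem}

The proof uses the interpolation of Miao and Xie \cite{MX} and the multiplicity count of Lewko \cite{Le}. Yu \cite{Yu} explains both arguments and extends them to degrees beyond $p$. The closest precedent for the conclusion is the work of Cochrane, Cochrane and Spencer \cite{CCS} on multiplicative subgroups. They obtain a relation of the same shape from the partial derivatives of an auxiliary polynomial, and show that the rational function is a monomial. Our proof of Theorem \ref{structure} ends in a similar way.

Below, $X\ll Y$ means $X\le CY$, and $X\lesssim Y$ means $X\le C(\log q)^CY$, with $C$ absolute. We may always assume that $q$ is large.

\section{Proof of Theorem \ref{main}}\label{mainsection}

Discarding $0$ affects only the constants, so let $A\subset\F_q^*$. Put
$$N=|A|,\qquad S=A+A,\qquad\Pi=A\cdot A.$$
Let $E(X,B)$ be the number of solutions of $x+b=x'+b'$ with $x,x'\in X$ and $b,b'\in B$, and let $E(X)=E(X,X)$. By Cauchy--Schwarz, $E(X)\ge|X|^4/|X+X|$.

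We use four lemmas, which are proved at the end of the section. The first produces the slopes.

\begin{lemma}\label{spectrum}
Suppose that $|S|,|\Pi|\le KN$ and $K^2N\le q/2$, and put $\theta=N^2/(K^2q)$. Let $w$ be a probability measure on $A$. Then there are numbers $\eta\ge\theta/16$ and $0<\beta\le1$, and non-empty sets $\Sigma,Z\subset\F_q^*$, such that
$$w(\{x\in A:\xi x\in Z\})\ge\beta\quad\text{for every }\xi\in\Sigma,$$
$$|Z|\lesssim\frac{\beta^2N}\eta,\qquad\eta^2|\Sigma|\gtrsim\frac{N^6}{qK^4E(A)}.$$
\end{lemma}

The second is a form of Garaev's argument.

\begin{lemma}\label{majorant}
Let $X,Y,Z\subset\F_q^*$ and $\tau>0$. Suppose that for every $x\in X$ there are at least $\tau$ elements $y\in Y$ with $xy\in Z$. Then for every $B\subset\F_q$,
$$E(X,B)\le\frac{2|X||Y||Z||B|^2}{\tau q}+\frac{q|Y||Z||B|}{\tau^2}.$$
\end{lemma}

The third describes the symmetries of a Frobenius relation.

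\begin{lemma}\label{symmetry}
Let $h\ge p$ be a power of $p$ and let $\Phi\in\F_q(U)$ have degree $\delta\ge1$. Put $V=\{x\in\F_q:\Phi(x^h)=x\}$, and consider the groups
$$H=\{t\in\F_q:\Phi(U+t^h)=\Phi(U)+t\},\qquad\Gamma=\{\gamma\in\F_q^*:\Phi(\gamma^hU)=\gamma\Phi(U)\}.$$
Then $|V|\le2h\delta$, $V+H=V$, $\Gamma V=V$ and $\Gamma H=H$. Moreover $|V\cap(V+t)|\le2\delta$ for $t\in\F_q\setminus H$, and $|V\cap\gamma V|\le2\delta$ for $\gamma\in\F_q^*\setminus\Gamma$.
\end{lemma}

The last is a variant of the third energy argument of Schoen and Shkredov \cite{SS}; see also \cite{LR2}.

\begin{lemma}\label{flat}
Suppose that $X$ is non-empty, $X+X\subset S$, $|X|^3\ge4|S|^2$, and $|X\cap(X+t)|\le\Delta$ for all $t\ne0$. Then
$$E(X,S)\ge\frac{|X|^6}{4\Delta^2|S|}.$$
\end{lemma}

\subsection{The parameters}
If $|S|,|\Pi|\le KN$, then Lemma \ref{majorant} with $X=Y=B=A$, $Z=\Pi$ and $\tau=N$ gives
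\begin{equation}\label{energy}
N^3/K\le E(A)\le2KN^4/q+qKN.
\end{equation}
This proves (\ref{optimal}) for $N\ge q^{2/3}$. The bound (\ref{sixfifths}) follows from Theorem \ref{structure}, which is proved independently in Section \ref{structuresection}. It implies Theorem \ref{main} for $N\le q^{7/12}$, since then $N^{41/23}q^{-8/23}\le N^{6/5}$. So let $N=q^\alpha$ with $7/12\le\alpha\le2/3$, and put
$$K=\min\left\{\sqrt{q/(2N)},\ N^{18/23}q^{-8/23-\epsilon}\right\},\qquad\theta=\frac{N^2}{K^2q}.$$
It suffices to derive a contradiction from $|S|,|\Pi|\le KN$ when $q$ is large in terms of $\epsilon$.

We claim that
\begin{equation}\label{room}
\begin{gathered}
K^7\le\theta^8N^2,\qquad K^{11}\le\theta^4N^3,\qquad K^3\le\theta^3N,\\
q^{1/3}\le\theta^2N/K,\qquad q^{1/2}\le\theta N,
\end{gathered}
\end{equation}
each with a fixed power of $q$ to spare, so that logarithms may be ignored in applying them. The first says that $K^{23}\le N^{18}q^{-8}$, and this holds with $q^{23\epsilon}$ to spare. The other four say that $\log_qK$ is at most
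$$\frac{11\alpha-4}{19},\qquad\frac{7\alpha-3}9,\qquad\alpha-\frac7{15},\qquad\frac{6\alpha-3}4,$$
respectively. We have $\log_qK\le\min\{(18\alpha-8)/23,\ 10/59\}$. This function is linear from the value $5/46$ at $\alpha=7/12$ to the value $10/59$ at $\alpha=39/59$, and constant afterwards. The four linear functions above are increasing and are strictly larger at both of these points. The claim follows.

Apply Lemma \ref{spectrum} with $w$ the uniform measure. Then $|Z|\ge\beta N$, and so $\beta\gtrsim\eta$. By (\ref{energy}), $E(A)\le3qKN$. Therefore
\begin{equation}\label{sizes}
1\ge\beta\gtrsim\eta\gg\theta,\qquad|Z|\lesssim\frac{\beta^2N}\eta,\qquad\eta^2|\Sigma|\gtrsim\frac{\theta^2N}K.
\end{equation}
In particular $\theta\lesssim1$, and $\beta N$ is large.

\subsection{A Frobenius relation}
Join each $\xi\in\Sigma$ to exactly $k_1=\lceil\beta N\rceil$ elements $x\in A$ with $\xi x\in Z$. Delete every $x$ with fewer than $\beta|\Sigma|/4$ neighbours. This removes at most a quarter of the edges, so at least half of the $\xi\in\Sigma$ keep at least $k=\lceil k_1/2\rceil$ neighbours. For each such $\xi$ and each $b\in A$ take the line $v=\xi(u-b)$. Mark on it the points $(x+b,\xi x)$ given by $k$ of the remaining neighbours $x$ of $\xi$.

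We have $n\ge N|\Sigma|/2$ lines, and the marked points lie in $P=S\times Z$. Here $k^2\le m=|P|\lesssim\beta^2KN^2/\eta$. By (\ref{sizes}),
$$\frac{m^2}{nk^2}\lesssim\frac{\beta^2K^2N}{\eta^2|\Sigma|}\lesssim\frac{\beta^2K^3}{\theta^2},$$
and by the third inequality in (\ref{room}) we get $m^2/(nk^2)\le k/250$. So Theorem \ref{frobenius} applies. If it selects the line with parameters $\xi,b$ and the function $\Phi_0$, put $\Phi(U)=\Phi_0(U+b^h)-b$ and $\delta=\deg\Phi$. Then
\begin{equation}\label{degrees}
\delta\lesssim\frac{\beta^2K^3}{\theta^2},\qquad h\delta\lesssim\frac{\beta KN}\eta.
\end{equation}
In the notation of Lemma \ref{symmetry}, we obtain a set $X\subset A\cap V$ with $\beta N\ll|X|\ll\beta N$ such that
\begin{equation}\label{popular}
|\{\xi\in\Sigma:\xi x\in Z\}|\ge\beta|\Sigma|/4\quad\text{for every }x\in X.
\end{equation}

\subsection{The groups $\Gamma$ and $H$}
By (\ref{popular}) and Cauchy--Schwarz, the number of solutions of $\xi x=\xi'x'$ with $x,x'\in X$ and $\xi,\xi'\in\Sigma$ is at least
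$$\frac{(\beta|X||\Sigma|/4)^2}{|Z|}\gtrsim\beta^2\eta N|\Sigma|^2.$$
By Lemma \ref{symmetry}, at most $2\delta|\Sigma|^2$ of them have $\xi/\xi'\notin\Gamma$. This is less than half of the total, by (\ref{degrees}) and the third inequality in (\ref{room}). At most $|\Gamma||X||\Sigma|$ solutions have $\xi/\xi'\in\Gamma$. Hence
\begin{equation}\label{gamma}
|\Gamma|\gtrsim\beta\eta|\Sigma|\gtrsim\theta^2N/K,
\end{equation}
and $|\Gamma|>q^{1/3}$ by (\ref{room}). The subfield $F$ generated by $\Gamma$ therefore has $q$ or $q^{1/2}$ elements.

We claim that $H=\{0\}$. By Lemma \ref{symmetry} and (\ref{sizes}), (\ref{degrees}), (\ref{gamma}),
$$|V|\lesssim\frac{KN}\theta=q\,\frac{K^3}N,\qquad\frac{|V|}{|\Gamma|}\lesssim\frac{KN}{\eta^2|\Sigma|}\lesssim\frac{K^2}{\theta^2}=q^{1/2}\frac{K^3}{\theta^{3/2}N}.$$
Also $|V|\ge|X|\gtrsim\theta N$. Thus (\ref{room}) gives
$$q^{1/2}<|V|<q,\qquad|V|<q^{1/2}|\Gamma|.$$
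Since $\Gamma H=H$, the group $H$ is a vector space over $F$. Since $V+H=V$, it is not all of $\F_q$. If $H\ne\{0\}$, it follows that $|H|=|F|=q^{1/2}$, and there is some $x\in V\setminus H$. The cosets $\gamma x+H$ with $\gamma\in\Gamma$ are then distinct and contained in $V$. So $|V|\ge q^{1/2}|\Gamma|$, which is false. This proves the claim.

\subsection{Conclusion}
By Lemma \ref{symmetry}, we now have $|X\cap(X+t)|\le2\delta$ for every $t\ne0$. Also $|X|^3\gtrsim\theta^3N^3$, so $|X|^3\ge4|S|^2$ by (\ref{room}). Lemma \ref{flat} and (\ref{degrees}) give
$$E(X,S)\gtrsim\frac{\beta^2\theta^4N^5}{K^7}.$$
On the other hand, (\ref{popular}) allows us to apply Lemma \ref{majorant} with $Y=\Sigma$, $B=S$ and $\tau=\beta|\Sigma|/4$. Since $\beta^2\eta|\Sigma|\gtrsim\theta^3N/K$ by (\ref{sizes}), we get
$$E(X,S)\lesssim\frac{\beta^2K^2N^4}{\eta q}+\frac{qKN^2}{\eta|\Sigma|}\lesssim\beta^2\left(K^4N^2+\frac{N^3}{\theta^4}\right).$$
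Hence $\theta^4N^3\lesssim K^{11}$ or $\theta^8N^2\lesssim K^7$. Both contradict (\ref{room}). It remains only to prove the lemmas.

\subsection{Proof of Lemma \ref{spectrum}}
Fix a non-trivial additive character $\chi$, write $\widehat f(\xi)=\sum_xf(x)\chi(\xi x)$, and identify sets with their indicator functions. For each $a\in A$, the equation $v/a+b=u$ has at least $N^2$ solutions $(v,b,u)\in\Pi\times A\times S$. That is,
$$N^2\le\frac1q\sum_\xi\widehat\Pi(\xi/a)\widehat A(\xi)\overline{\widehat S(\xi)}.$$
The term $\xi=0$ contributes at most $K^2N^3/q\le N^2/2$. Setting $G(\xi)=\sum_aw(a)|\widehat\Pi(\xi/a)|$ and averaging over $a$, we get
$$\sum_{\xi\ne0}G(\xi)|\widehat A(\xi)||\widehat S(\xi)|\ge qN^2/2.$$
By Plancherel, $\sum|\widehat A||\widehat S|\le qN\sqrt K$. So the $\xi$ with $G(\xi)<G_0=N/(4\sqrt K)$ contribute at most $qN^2/4$. Since $\sum|\widehat A|^4=qE(A)$ and $\sum|\widehat S|^2\le qKN$, H\"older's inequality gives
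$$\sum_{\xi\ne0,\ G(\xi)\ge G_0}G(\xi)^4\gg\frac{qN^6}{K^2E(A)}.$$
As $G\le q$, dyadic pigeonholing yields $G_1\ge G_0$ and a set $\Sigma_1\subset\F_q^*$ on which $G\ge G_1$, with
$$G_1^4|\Sigma_1|\gtrsim\frac{qN^6}{K^2E(A)}.$$
Put $\eta=G_1^2/(qK)$. Then $\eta\ge\theta/16$ and $\eta^2|\Sigma_1|\gtrsim N^6/(qK^4E(A))$.

For $j\ge-1$ let $Z_j=\{z\ne0:2^jG_1\le|\widehat\Pi(z)|<2^{j+1}G_1\}$. Only $O(\log q)$ of these sets are non-empty, and $|Z_j|\le4^{-j}N/\eta$ by Plancherel. If $\xi\in\Sigma_1$, then the $a$ with $|\widehat\Pi(\xi/a)|<G_1/2$ contribute at most $G_1/2$ to $G(\xi)$. So for some $j$,
$$w(\{a:\xi/a\in Z_j\})\ge c2^{-j}/\log q.$$
A single $j$ works for all $\xi$ in a subset $\Sigma_2\subset\Sigma_1$ with $|\Sigma_2|\gtrsim|\Sigma_1|$. Take $\beta=c2^{-j}/\log q$, and let $\Sigma$ and $Z$ consist of the reciprocals of the elements of $\Sigma_2$ and $Z_j$. \qed

\subsection{Proof of Lemma \ref{majorant}}
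The function $g(x)=\tau^{-1}|\{(y,z)\in Y\times Z:z/y=x\}|$ is non-negative, and is at least $1$ on $X$. We have $\widehat g(0)=|Y||Z|/\tau$. By Cauchy--Schwarz and Plancherel, $|\widehat g(\xi)|\le\sqrt{q|Y||Z|}/\tau$ for $\xi\ne0$. Therefore
$$E(X,B)\le\frac1q\sum_\xi\widehat g(\xi)\overline{\widehat X(\xi)}|\widehat B(\xi)|^2\le\frac{|X||Y||Z||B|^2}{\tau q}+\frac{\sqrt{q|Y||Z|}}\tau\sqrt{|B|E(X,B)}.$$
The last term is at most $\frac12E(X,B)+\frac12q|Y||Z||B|\tau^{-2}$, and the lemma follows. \qed

\subsection{Proof of Lemma \ref{symmetry}}
The rational function $\Phi(x^h)-x$ has derivative $-1$, so it is non-zero, and it has degree at most $h\delta+1$. This bounds $|V|$. The invariance of $V$ is immediate from the definitions. For $\gamma\in\Gamma$ and $t\in H$,
$$\Phi(U+\gamma^ht^h)=\gamma\Phi(\gamma^{-h}U+t^h)=\gamma\Phi(\gamma^{-h}U)+\gamma t=\Phi(U)+\gamma t,$$
so $\gamma t\in H$. If $x$ and $x+t$ lie in $V$, then $x^h$ is a zero of $\Phi(U+t^h)-\Phi(U)-t$. For $t\notin H$ this is a non-zero function of degree at most $2\delta$, and $x\mapsto x^h$ is injective. The same argument with $\Phi(\gamma^hU)-\gamma\Phi(U)$ gives the last assertion. \qed

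\subsection{Proof of Lemma \ref{flat}}
Let $r(t)=|X\cap(X+t)|$ and $E^*=\sum_{t\ne0}r(t)^2$. Since $|X|^2\ge2|S|$,
$$E^*\ge\frac{|X|^4}{|S|}-|X|^2\ge\frac{|X|^4}{2|S|}.$$
Also $E^*\le\Delta|X|^2$, so $\Delta E^*\ge|X|^6/(4|S|^2)\ge|X|^3$.

For $s,s'\in S$, let $\nu(s,s')$ count the triples $(x,y,z)\in X^3$ with $x+z=s$ and $y+z=s'$. Then
$$\sum_{s,s'}\nu(s,s')^2=\sum_tr(t)^3\le|X|^3+\Delta E^*\le2\Delta E^*,$$
while $\sum_{s\ne s'}r(s-s')^2\le\Delta E(X,S)$. By Cauchy--Schwarz,
$$(|X|E^*)^2=\Big(\sum_{s\ne s'}\nu(s,s')r(s-s')\Big)^2\le2\Delta^2E^*E(X,S).$$
The lower bound for $E^*$ finishes the proof. \qed

\section{Proof of Theorem \ref{prime}}

We keep the notation of Section \ref{mainsection}, with $q=p$, but now let $K=\max\{|S|,|\Pi|\}/N$. We may assume that $K^2N\le p/2$, since otherwise (\ref{optimal}) holds. It is then enough to show that
\begin{equation}\label{primegoal}
N^3\lesssim pK^5.
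\end{equation}

Write $E=E(A)\ge N^3/K$ and $r(t)=|A\cap(A+t)|$. Choose a dyadic level set $D=\{t:\Delta\le r(t)<2\Delta\}$ with $|D|\Delta^2\gtrsim E$. Since $|D|\Delta\le N^2$,
\begin{equation}\label{level}
\Delta\gtrsim E/N^2\ge N/K,\qquad|D|\Delta^3\gtrsim E^2/N^2.
\end{equation}
Apply Lemma \ref{spectrum} with $w(x)$ proportional to $|\{y\in A:x-y\in D\}|$. For each $\xi\in\Sigma$ there are then at least $\beta|D|\Delta$ pairs $(x,y)\in A^2$ with $x-y\in D$ and $\xi x\in Z$. Each such triple $(\xi,x,y)$ gives a different incidence, between the point $(x-y,\xi x)$ and the line $v=\xi(u+y)$. So the $m=|D||Z|$ points of $D\times Z$ and these $n=N|\Sigma|$ lines determine
$$I\ge\beta|D|\Delta|\Sigma|$$
incidences.

Each line contains at most $\min\{|D|,|Z|\}\le\sqrt m$ of the points, and each point lies on at most $\min\{N,|\Sigma|\}\le\sqrt n$ of the lines. Hence $I\le(mn)^{2/3}$ if $m>n^2$ or $n>m^2$. In the remaining case $m+n\le2(mn)^{2/3}$. In every case, Theorem \ref{st} gives
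$$\beta|D|\Delta|\Sigma|\ll\big(|D||Z|N|\Sigma|\big)^{2/3}+|D||Z|N|\Sigma|/p.$$

Suppose that the first term on the right is the larger. Cubing, and using $|Z|\lesssim\beta^2N/\eta$ and $\beta\le1$, we find that
$$\eta^2|\Sigma|\cdot|D|\Delta^3\lesssim N^4.$$
By Lemma \ref{spectrum} and (\ref{level}), the left side is $\gtrsim N^4E/(pK^4)$. Thus $E\lesssim pK^4$, which implies (\ref{primegoal}).

If the second term is the larger, then $\Delta\lesssim N^2/(\eta p)\ll K^2$. By (\ref{level}), $N\lesssim K^3$. Hence $N^2\lesssim K^3N\le pK$ and $N^3\lesssim pK^4$, so (\ref{primegoal}) holds again. \qed

\section{Proof of Theorem \ref{structure}}\label{structuresection}

Suppose that the first alternative fails, with $c$ small. Then $|A|>1/c$. Let $A_0=A\setminus\{0\}$, $N=|A_0|$ and $m=m_1m_2$, so that
$$m^2\max\{m_1,m_2\}\le2cN^6.$$
We use Elekes's configuration. Let $P=(A+A)\times(A\cdot A)$. For $a,b\in A_0$, mark on the line $v=a(u-b)$ the $N$ points $(x+b,ax)$ with $x\in A_0$. As $m^2\le2cN^5$, Theorem \ref{frobenius} applies with $k=N$ and $n=N^2$. Translating as in Section \ref{mainsection}, we obtain a set $X\subset A_0$ with $|X|\ge3N/4>|A|/2$ on which $\Phi(x^h)=x$. The degree $\delta$ of $\Phi$ satisfies
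$$1\le\delta\le\frac{40cN^2}{\max\{m_1,m_2\}},\qquad h\delta\le\frac{5m}N.$$

With $H$ and $\Gamma$ as in Lemma \ref{symmetry},
$$\frac{|X|^4}{m_1}\le\sum_t|X\cap(X+t)|^2\le(|H|+2\delta)|X|^2.$$
For small $c$ we have $|X|^2/m_1>3\delta$, and so $|H|>\delta$. The same computation with dilates in place of translates, and $m_2$ in place of $m_1$, gives $|\Gamma|>\delta$.

The set of finite poles of $\Phi$ in $\overline{\F}_q$ has at most $\delta$ elements, and is invariant under translation by $t^h$ for each $t\in H$. It is therefore empty, and $\Phi$ is a polynomial. If $U^i$ and $U^j$ both occur in $\Phi$, then $\gamma^{hi}=\gamma=\gamma^{hj}$ for all $\gamma\in\Gamma$. Thus $\gamma^{i-j}=1$ for more than $\delta$ values of $\gamma$, and $i=j$. So $\Phi=\phi U^\delta$ for some $\phi\ne0$. For a non-zero $t\in H$ the polynomial $(U+t^h)^\delta-U^\delta$ is constant, and this forces $\delta$ to be a power of $p$.

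It follows that $F=\{y\in\F_q:y^{h\delta}=y\}$ is a subfield with at most $h\delta\le5m/N$ elements. Since $\phi x^{h\delta}=x$ on $X$, we have $X\subset\lambda F$ for any $\lambda\in X$. \qed

\section{Proof of Theorem \ref{example}}

Write $q=s^3$ and fix $t\in\F_q\setminus\F_s$. We work inside the plane $\F_s+\F_st$; such planes also arise in the work of Murphy and Petridis \cite{MP} on products of differences. Choose $B\subset\F_s$ with $|B|=\lceil N/(s-1)\rceil$, which is possible because $N\le s^2/2$. The set
$$\{\lambda(t+b):\lambda\in\F_s^*,\ b\in B\}$$
has $(s-1)|B|\ge N$ elements. Let $A$ consist of any $N$ of them. Then $A+A$ lies in the plane, so $|A+A|\le s^2$. Every element of $A\cdot A$ has the form $\lambda(t+b)(t+b')$, so $|A\cdot A|\le(s-1)|B|^2\le8N^2/s$. \qed

\section{Proof of Theorem \ref{frobenius}}

We use B\'ezout's theorem on $\mathbb P^1\times\mathbb P^1$ in the following form. Two coprime polynomials in two variables over a field, each of degree at most $i$ in the first variable and at most $j$ in the second, have at most $2ij$ common zeros, counted with multiplicity.

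Say that $Q\in\F_q[x,y,z]$ \emph{vanishes on} the line $y=z_0x+b_0$ if $Q(x,z_0x+b_0,z_0)$ is the zero polynomial. The \emph{bidegree} of $Q$ is the pair formed by its total degree in $x,y$ and its degree in $z$. If $Q$ has degree at most $e$ in $z$, then for any point $(x_0,y_0)$,
\begin{equation}\label{taylor}
Q(x_0+t,y_0+zt,z)=\sum_jc_j(z)t^j,\qquad\deg c_j\le e+j.
\end{equation}

\subsection{An irreducible polynomial}
Let $e=\lceil4m/k^2\rceil\le5m/k^2$ and $d=ke-1\le5m/k$. The polynomials of bidegree at most $(d,e)$ form a space of dimension greater than $(e+1)k^2e^2/2>2e^2m$. Requiring $c_0=\dots=c_{e-1}=0$ in (\ref{taylor}) at every point of $P$ imposes at most $2e^2m$ linear conditions. So some $Q\ne0$ satisfies them. Its restriction to a line of $L$ has $k$ roots of multiplicity at least $e$, and $ke>d$. Hence $Q$ vanishes on every line of $L$.

Factor $Q$ into irreducibles, and assign each line to one factor that vanishes on it. Bidegrees add under multiplication. So there is a factor $Q_1$, of bidegree $(d_1,e_1)$, whose set $L_1$ of lines has size
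$$n_1\ge\frac n2\left(\frac{d_1}d+\frac{e_1}e\right).$$
Put $r=kn_1/m$ and $\sigma=m^2/(nk^3)\le1/250$. Then $d_1\le10\sigma rk$ and $e_1\le10\sigma r$. Together with $d_1\le5m/k$, these give
\begin{equation}\label{factor}
e_1\le\frac r{25},\qquad d_1^2\le\frac{rm}5,\qquad d_1e_1\le\frac{n_1}5.
\end{equation}
If $e_1=0$, then $Q_1$ is the equation of a line, so $n_1=d_1=1$ and $1\le10\sigma k^2/m<1$. Therefore $e_1\ge1$ and $r\ge25$.

For $\pi=(x_0,y_0)\in P$, let $\rho(\pi)$ be the number of lines of $L_1$ on which $\pi$ is marked. Thus $\sum_\pi\rho(\pi)=rm$. In the expansion (\ref{taylor}) for $Q_1$, every $c_j$ vanishes at the slopes of these lines. So $c_j=0$ for all $j<\rho(\pi)-e_1$.

\subsection{Inseparability}
Change variables by $b=y-zx$, and write
$$Q_1(x,b+zx,z)=R(x^h,b,z),\qquad R\in\F_q[U,b,z],$$
with $h$ as large a power of $p$ as possible, allowing $h=1$. If the left side does not involve $x$, let $h$ be any power of $p$ exceeding $r$. Then $R$ is irreducible, $\deg_UR\le d_1/h$ and $\deg_bR\le d_1$. By what we have just seen, if $\rho(\pi)>e_1$ then
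\begin{equation}\label{contact}
t^{\rho(\pi)-e_1}\ \text{ divides }\ R(x_0^h+t^h,\ y_0-zx_0,\ z).
\end{equation}

We claim that $h\ge r/2$. We may assume that $R$ involves $U$. Then the partial derivative $R_U$ is non-zero, by the choice of $h$. By Gauss's lemma, $R$ and $R_U$ are coprime in $\F_q(z)[U,b]$. The points $(x_0^h,y_0-zx_0)\in\F_q(z)^2$ attached to different $\pi$ are distinct. By (\ref{contact}), the restrictions of $R$ and $R_U$ to the line $b=y_0-zx_0$ both vanish at $U=x_0^h$ to order at least $(\rho(\pi)-e_1)/h-1$. Their intersection multiplicity at that point is at least this number. B\'ezout's theorem gives
$$\sum_{\pi\in P}\left(\frac{\rho(\pi)-e_1}h-1\right)\le\frac{2d_1^2}h.$$
So $rm\le m(e_1+h)+2d_1^2$, and the claim follows from (\ref{factor}). In particular $h\ge p$, and
\begin{equation}\label{smalldegree}
\deg_UR\le\frac{2d_1}r\le20\sigma k<\frac k8.
\end{equation}

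\subsection{The relation}
The derivatives $R_b$ and $R_z$ are not both zero, since otherwise $Q_1$ would be a $p$-th power. In the original variables, $R_b(x^h,b,z)$ and $R_z(x^h,b,z)$ are $\partial_yQ_1$ and $(\partial_z+x\partial_y)Q_1$. Let $Q_2$ be a non-zero one of these two polynomials. It has degree at most $d_1$ in $y$ and at most $e_1$ in $z$. It is coprime to $Q_1$, because $Q_1$ is irreducible and $Q_2$ has smaller degree in one of the coordinates $b,z$.

A line $y=z_0x+b_0$ of $L_1$ on which $Q_2$ vanishes gives the common zero $(y,z)=(z_0x+b_0,z_0)$ of $Q_1$ and $Q_2$ over $\F_q(x)$. By Gauss's lemma and B\'ezout's theorem, there are at most $2d_1e_1\le2n_1/5$ such lines. The points with $\rho(\pi)\le e_1$ account for at most $me_1\le kn_1/25$ marks. So at most $8n_1/25$ lines of $L_1$ carry more than $k/8$ of these marks.

Hence there is a line $\ell\in L_1$, say $y=z_0x+b_0$, with two properties. First, the polynomials
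$$f(U)=R_z(U,b_0,z_0),\qquad g(U)=R_b(U,b_0,z_0)$$
are not both zero. Second, at least $7k/8$ of the points marked on $\ell$ have $\rho(\pi)>e_1$. For each of these points, (\ref{contact}) shows that $R(x_0^h,y_0-zx_0,z)$ is the zero polynomial in $z$. Differentiating it and setting $z=z_0$, we get
$$f(x_0^h)=x_0\,g(x_0^h).$$

If $g$ were zero, then $f$ would have more roots than (\ref{smalldegree}) allows. So $g\ne0$, and $g(x_0^h)$ vanishes for fewer than $k/8$ of the points. The function $\Phi=f/g$ therefore satisfies $\Phi(x_0^h)=x_0$ at no fewer than $3k/4$ marked points. It is non-constant because $3k/4>1$. Finally, $\deg\Phi\le20\sigma k=20m^2/(nk^2)$ by (\ref{smalldegree}), and $h\deg\Phi\le d_1\le5m/k$. \qed

\end{document}
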